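\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}

\title[Diffusion in Arnold's example]{Diffusion in Arnold's example without an exponentially small parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold's example of instability contains two parameters, $\eps$ and $\mu$, and his proof requires $\mu$ to be exponentially small with respect to $\eps$. We prove that there is an absolute constant $\mu_0$ such that, for every fixed $0<\mu<\mu_0$ and every $\eps>0$ outside a countable set, the action visits any prescribed sequence of intervals along some orbit. Thus a convex integrable Hamiltonian, perturbed by $\eps$ times a fixed trigonometric polynomial, has orbits with unbounded action for all but countably many $\eps>0$.
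\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the time-periodic Hamiltonian
\begin{equation}\label{H}
H=\frac{p^2+I^2}{2}+\eps(\cos q-1)\bigl(1+\mu(\sin\varphi+\cos t)\bigr),
\end{equation}
where $q,\varphi$ are the angles conjugate to the actions $p,I$. In 1964 Arnold \cite{Ar} proved that, given $0<I_-<I_+$ and $\eps>0$, for all sufficiently small $\mu>0$ some orbit travels from $I<I_-$ to $I>I_+$. This was the first instance of what is now called Arnold diffusion.

The second parameter is there for a technical reason. The tori $\{p=q=0,\ I=\omega\}$ are invariant, and the diffusing orbits follow intersections of their stable and unstable manifolds. Arnold finds the intersections by expanding in $\mu$. The first order term is exponentially small in $1/\sqrt\eps$, so it is known to dominate the remainder $O(\mu^2)$ only when $\mu$ is exponentially small as well. The argument therefore says nothing about $H_0+\eps H_1$ with $H_1$ fixed and $\eps\to0$, which is the usual setting of perturbation theory. Nor does it apply when $\mu$ is of the order of a power of $\eps$. Removing this restriction is a long-standing problem, see \cite{Lo,LMS,Sa,SV}.

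The difficulty is that higher orders in $\mu$ create harmonics $k_1\varphi+k_2t$ with $k_1\omega+k_2$ small, and these can be far larger than the first order term. Upper bounds for the splitting of the manifolds were proved by Sauzin \cite{Sa} and by Lochak, Marco and Sauzin \cite{LMS}. Asymptotic formulae are known in related models for special frequencies, such as quadratic irrationals, when the perturbation already contains the relevant harmonics \cite{DGJS,DGG}. They do not produce a drift of order one, which needs a chain of exponentially close frequencies. Systems with three time scales are treated in \cite{GGM}, and the case $\mu=\eps$ of \eqref{H} was studied formally and numerically by Sim\'o and Valls \cite{SV}.

For finitely differentiable perturbations of convex integrable systems, diffusion is known to be typical \cite{BKZ,Ch,KZ}. In the analytic category, genericity is known when hyperbolicity is present before the perturbation is added \cite{CL,GT}. There are also analytic near-integrable examples in which the shape of the perturbation changes with its size \cite{Bes,FM,LM,Zh}; see \cite{FPSS} for recent work near elliptic equilibria. We know of no earlier example with $H_0$ strictly convex and $H_1$ analytic and fixed in which a drift of order one has been proved for arbitrarily small $\eps$.

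In this paper we show that \eqref{H} is such an example. \emph{For every fixed $\mu\in(0,\mu_0)$ and all but countably many $\eps>0$, there are orbits along which $I$ visits any prescribed sequence of open intervals} (Theorem \ref{main}).

Our starting point is the way in which Gaiv\~ao \cite{Ga} proves that the Stokes constant of the $1:-1$ resonance is generically non-zero. Following Lazutkin \cite{La}, he compares stable and unstable solutions in a complex domain. He computes their difference to first order in an auxiliary parameter by residues, and then uses analytic dependence on the parameter to leave the perturbative regime. We use both steps. The first shows that the two manifolds of a torus never coincide; for \eqref{H} a complex extension of this kind was constructed in \cite{Sa}. The second shows that, for each fixed $\omega$, a symmetric homoclinic orbit is transverse for $(\eps,\mu)$ outside a proper analytic set.

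This is not enough, because there are uncountably many frequencies and their exceptional sets could cover all parameters. The main new step is that only countably many frequencies can ever stop the diffusion. By studying orbits with two homoclinic excursions, we show that at such a frequency the contraction rate of the torus satisfies a cohomological equation, whose solution is determined by a curve of homoclinic orbits. If this happened for uncountably many $\omega$, the equation would hold with an error $e^{-ck^2}$ at a sequence of rational frequencies $h/k$. On the other hand, Hill's determinant shows that the error is at least $e^{-Ck}$.

Several ingredients are borrowed. The construction of orbits from critical points of a reduced action follows Bessi \cite{Bes} and Berti and Bolle \cite{BB}. That the obstruction to diffusion is a non-contractible family of homoclinic orbits is familiar from the variational theory \cite{Ma,CY,Be} and, in geometric form, from \cite{Mo,GT}. The use of resonances to obstruct a family of cohomological equations goes back to Poincar\'e.

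The paper is organized as follows. Section \ref{prelim} fixes notation and collects some standard facts. The results are stated in Section \ref{results}. Section \ref{complex} constructs the stable solutions and proves that the manifolds split. Section \ref{transitions} joins these solutions into orbits, Section \ref{hill} studies a Hill equation, and Section \ref{proofcount} proves the countability statement.

\section{Preliminaries}\label{prelim}

After translating $\varphi$ and $t$, the last factor of \eqref{H} becomes
$a(\varphi,t)=1-\mu(\cos\varphi+\cos t)$. Then $I=\dot\varphi$ and the equations of motion are
\begin{equation}\label{EL}
\ddot q=\eps a(\varphi,t)\sin q,\qquad \ddot\varphi=\eps\mu\sin\varphi\,(1-\cos q).
\end{equation}
For any $\omega\in\R$ these are the Euler--Lagrange equations of
$$
L_\omega=\tfrac12\dot q^2+\tfrac12(\dot\varphi-\omega)^2+\eps a(\varphi,t)(1-\cos q).
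$$
We regard $\theta=(\varphi,t)$ as a point of $\R^2$. The equations are invariant under $q\mapsto q+2\pi$, under $\theta\mapsto\theta+2\pi\bn$ with $\bn=(n_1,n_2)\in\Z^2$, and under the reflection $(q,\varphi,t)\mapsto(-q,-\varphi,-t)$. We put
$$
\Omega=\omega/\sqrt\eps,\qquad \nu=1/\sqrt\eps,\qquad \sh{\bn}=2\pi(n_1-\omega n_2).
$$
Primes on solutions denote derivatives with respect to the scaled time $s=\sqrt\eps(t-t_0)$. The separatrix of the pendulum is $q_0(s)=-4\arctan e^{-s}$. It satisfies $q_0(0)=-\pi$, $q_0'=2/\cosh s$ and $1-\cos q_0=2/\cosh^2s$. By residues, for $|\mathrm{Im}\,u|<\pi/2$,
\begin{equation}\label{residue}
\int_\R\frac{2e^{i\Omega s}\,ds}{\cosh^2(u+s)}=K(\Omega)e^{-i\Omega u},\qquad K(\Omega)=\frac{2\pi\Omega}{\sinh(\pi\Omega/2)}>0 .
\end{equation}

We call a smooth function \emph{Gevrey} if on each compact set $|\partial^\alpha F|\le C^{1+|\alpha|}(|\alpha|!)^2$. This class is stable under products, differentiation, composition and integration over compact intervals, and the implicit function theorem holds in it \cite{Ko}. If the zeros of a Gevrey function of one variable accumulate at $\omega_*$, then all its derivatives vanish there. Taylor's formula, taken to the optimal order, then gives
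\begin{equation}\label{flat}
|F(\omega)|\le Ce^{-c/|\omega-\omega_*|}
\end{equation}
near $\omega_*$, with constants that depend only on the Gevrey bounds.

A function $F(\omega,\lambda)$ on an open subset of $\R\times\R^r$ is \emph{admissible} if it is Gevrey in all variables and real analytic in $\lambda$ for each $\omega$.

\begin{lemma}\label{zeros}
Let $Z$ be the common zero set of countably many admissible functions. Suppose that the projection of $Z$ to the $\omega$-axis is uncountable. Then there are an irrational $\omega_*$, a Gevrey map $g$ defined near $\omega_*$, and a sequence $\omega_l\to\omega_*$ with $\omega_l\ne\omega_*$, such that $(\omega_*,g(\omega_*))$ and all $(\omega_l,g(\omega_l))$ belong to $Z$.
\end{lemma}

\begin{proof}
We use induction on $r$. The case $r=0$ holds because an uncountable subset of $\R$ contains an irrational point that is not isolated in it.

Let $r\ge1$ and $(\omega,\lambda)\in Z$. If all the functions $F(\omega,\cdot)$ vanish near $\lambda$, then $(\omega,\lambda')\in Z$ for some $\lambda'\in\mathbb{Q}^r$. If this occurs for uncountably many $\omega$, one $\lambda'$ serves for uncountably many of them, and we take $g$ constant.

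At every other point of $Z$, some $\partial_\lambda^\alpha F$ vanishes and has non-zero $\lambda$-gradient. These points are covered by countably many graphs, on each of which one coordinate of $\lambda$ is an admissible function of $\omega$ and the other coordinates. One of the graphs meets $Z$ in a set with uncountable projection. We restrict the functions to it and apply the induction hypothesis.
\end{proof}

We also need two facts from real analytic geometry \cite{DM}. The first is the \L ojasiewicz inequality: a non-negative, doubly periodic analytic function on $\R^2$ with zero set $\mathcal M\neq\emptyset$ is bounded below by $c\,\mathrm{dist}(\cdot,\mathcal M)^N$ for some $c,N>0$. The second is analytic selection. If $x,y$ are analytic near a compact semianalytic set $X$, one can choose a minimum point of $y$ on each non-empty fibre of $x|_X$ so that it depends analytically on the value of $x$, outside a finite set of values.

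\section{Main results}\label{results}

Let $\mathcal P=\{(\eps,\mu):\eps>0,\ 0<\mu<\mu_0\}$. The constant $\mu_0>0$ is absolute, and is decreased finitely many times in the proofs. All statements refer to $(\eps,\mu)\in\mathcal P$.

\subsection{Stable and unstable solutions}

\begin{theorem}[Stable solutions]\label{stable}
For $\omega\in\R$ and $\theta=(\varphi_0,t_0)\in\R^2$, system \eqref{EL} has a solution $\gamma^+(\theta,\omega)=(q,\varphi)$ on $t\ge t_0$ with $q(t_0)=-\pi$, $\dot q(t_0)>0$ and $\varphi(t_0)=\varphi_0$. It has the following properties, with absolute constants.
\begin{enumerate}
\item The difference $q-q_0(s)$ and its $s$-derivative are $O(\mu e^{-0.9s})$. For some number $x^+=x^+(\theta)$, the function $\varphi-\omega t-x^+$ and its first two $s$-derivatives are $O(e^{-1.8s})$.
\item There is a function $m(\theta)$, with $0.9\le m/\sqrt\eps\le1.1$, such that for every $x\in\R$
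$$
z(t;x)=\exp\Bigl(-\int_0^tm(x+\omega\tau,\tau)\,d\tau\Bigr)\quad\text{solves}\quad\ddot z=\eps a(x+\omega t,t)z .
$$
Moreover $q=-A(\theta)z(t;x^+)/z(t_0;x^+)+O(e^{-2.7s})$ with $3\le A\le5$, and this relation can be differentiated once in $s$.
\item Let $S^+(\theta)=\int_{t_0}^\infty L_\omega\,dt$ along $\gamma^+$. The functions $S^+$, $x^+-\varphi_0+\omega t_0$, $A$ and $m$ are $2\pi$-periodic in $\theta$ and admissible, with $\lambda=(\theta,\eps,\mu)$. Also $\partial_\omega^2S^+=O(1/\sqrt\eps)$ and
\begin{equation}\label{dS}
\begin{gathered}
\partial_{\varphi_0}S^+=\omega-\dot\varphi(t_0),\qquad\partial_{t_0}S^+=H(t_0)-\tfrac12\omega^2,\\
\partial_\omega S^+=\varphi_0-\omega t_0-x^+,
\end{gathered}
\end{equation}
where $H(t_0)$ is the initial energy of $\gamma^+$.
\end{enumerate}
\end{theorem}

This theorem is proved in Section \ref{complex}. We show the dependence on $\omega$ only when it is needed. Define
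$$
y^+(\theta)=\log A(\theta)-\log z(t_0;x^+(\theta)),
$$
so that $q\sim-e^{y^+}z(t;x^+)$ as $t\to\infty$. A change of variable in the integral gives
\begin{equation}\label{shift}
x^+(\theta+2\pi\bn)=x^+(\theta)+\sh\bn,\qquad y^+(\theta+2\pi\bn)=y^+(\theta)+b_\bn(x^+(\theta)),
\end{equation}
where
\begin{equation}\label{cocycle}
b_\bn(x)=\int_{-2\pi n_2}^0m(x+\omega\tau,\tau)\,d\tau,\qquad b_{\bn+\bn'}(x)=b_\bn(x)+b_{\bn'}(x+\sh\bn).
\end{equation}

The unstable solution $\gamma^-(\theta,\omega)$ is the reflection of $\gamma^+(-\theta,\omega)$. It is defined for $t\le t_0$ and goes from $q=0$ to $q=\pi$. Accordingly we set
$$
S^-(\theta)=S^+(-\theta),\qquad x^-(\theta)=-x^+(-\theta),\qquad y^-(\theta)=y^+(-\theta).
$$

\subsection{The splitting potential}
Let $\Delta=S^-+S^+$. By \eqref{dS}, its critical points are the points where $\gamma^-$ and $\gamma^+$ join into a homoclinic orbit.

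\begin{theorem}[Splitting]\label{split}
For every $\omega\in\R$ the function $\theta\mapsto\Delta(\theta)$ is not constant.
\end{theorem}

Since $\Delta$ is even, $\theta=0$ is a critical point. Let $D_\omega(\eps,\mu)$ be the determinant of the Hessian of $\Delta$ at this point.

\begin{lemma}\label{D}
For each $\omega$ the function $D_\omega$ is analytic on $\mathcal P$. It is positive when $\eps\ge\max\{1,\omega^2\}$. For fixed $\eps$ it is positive for all sufficiently small $\mu$.
\end{lemma}

Both results are proved in Section \ref{complex}.

\subsection{Passable frequencies}
For $\theta_i=(\varphi_i,t_i)$, $i=1,2$, let $T=\sqrt\eps(t_2-t_1)$ and
$$
\Phi(\omega)=\omega(\varphi_2-\varphi_1)-\tfrac12\omega^2(t_2-t_1)+S^+(\theta_1,\omega)+S^-(\theta_2,\omega).
$$
By Theorem \ref{stable},
\begin{equation}\label{Phi}
\Phi'(\omega)=x^-(\theta_2,\omega)-x^+(\theta_1,\omega),\qquad\Phi''(\omega)=-(T+O(1))/\sqrt\eps .
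\end{equation}
Hence for large $T$ the function $\Phi$ has a unique maximum point $\tilde\omega$. It differs by $O(\sqrt\eps/T)$ from the \emph{slope} $(\varphi_2-\varphi_1)/(t_2-t_1)$. We also define
$$
W(\theta_1,\theta_2,\omega)=\varpi(x^+(\theta_1))\,e^{y^+(\theta_1)+y^-(\theta_2)},\qquad\varpi(x)=m(x,0)+m(-x,0).
$$

\begin{proposition}\label{trans}
Fix $(\eps,\mu)$. For $T$ larger than some $T_0$ there is a solution of \eqref{EL} on $[t_1,t_2]$ from $(q,\varphi)=(-\pi,\varphi_1)$ to $(\pi,\varphi_2)$. It depends smoothly on $(\theta_1,\theta_2)$ and is equivariant under translations by $2\pi\Z^2$.

Its velocities at $t_1$ and $t_2$ differ by $O(e^{-T/2})$ from those of $\gamma^+(\theta_1,\tilde\omega)$ and $\gamma^-(\theta_2,\tilde\omega)$. At the middle time, $\dot\varphi=\tilde\omega+O(e^{-T/2})$. Its action $S=\int L_0\,dt$ satisfies
\begin{equation}\label{action}
S(\theta_1,\theta_2)=\Phi(\tilde\omega)+(1+o(1))\,W(\theta_1,\theta_2,\tilde\omega)
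\end{equation}
uniformly as $T\to\infty$, and $ce^{-1.1T}\le W(\theta_1,\theta_2,\tilde\omega)\le Ce^{-0.9T}$.
\end{proposition}

The splitting potential for orbits with two excursions is
$$
\Delta_2(\theta_1,\theta_2)=S^-(\theta_1)+S(\theta_1,\theta_2)-\omega(\varphi_2-\varphi_1)+\tfrac12\omega^2(t_2-t_1)+S^+(\theta_2).
$$
It is defined for $T>T_0$, and \eqref{action} gives
\begin{equation}\label{Delta2}
\Delta_2=\Delta(\theta_1)+\Delta(\theta_2)+\bigl[\Phi(\tilde\omega)-\Phi(\omega)\bigr]+(1+o(1))\,W(\theta_1,\theta_2,\tilde\omega).
\end{equation}

A \emph{block} for a smooth function $f$ is a non-empty compact set of one of the following kinds:
\begin{enumerate}
\item[(a)] a domain with smooth boundary, on which $-\nabla f$ points strictly inwards;
\item[(b)] a planar topological disc with smooth boundary, on which $-\nabla f$ points strictly outwards;
\item[(c)] a planar rectangle such that $-\nabla f$ crosses two opposite sides strictly inwards and the other two strictly outwards.
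\end{enumerate}
We say that $\omega$ is \emph{passable} for $(\eps,\mu)$ if $\Delta$ or $\Delta_2$ has a block. A non-degenerate critical point of $\Delta$ lies in a block, so $\omega$ is passable whenever $D_\omega(\eps,\mu)\ne0$.

\begin{proposition}\label{shadow}
Suppose that every $\omega\in\R$ is passable for $(\eps,\mu)$. Then for every sequence of non-empty open intervals $U_1,U_2,\dots$ there are an orbit of \eqref{H} and times $\tau_1<\tau_2<\cdots$ such that $I(\tau_l)\in U_l$ for all $l$.
\end{proposition}

These two propositions are proved in Section \ref{transitions}. The central result of the paper is the following one, which is proved in Section \ref{proofcount}.

\begin{theorem}[Countability]\label{count}
There is a countable set $\mathcal N\subset\R$ such that every $\omega\notin\mathcal N$ is passable for every $(\eps,\mu)\in\mathcal P$.
\end{theorem}

\subsection{Diffusion}
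We say that \eqref{H} \emph{diffuses} if the conclusion of Proposition \ref{shadow} holds. In that case it has orbits along which $I$ is unbounded.

\begin{theorem}[Diffusion]\label{main}
The Hamiltonian \eqref{H} diffuses for all $(\eps,\mu)\in\mathcal P$ outside a countable union of proper analytic subsets of $\mathcal P$. Moreover:
\begin{enumerate}
\item for each fixed $\mu\in(0,\mu_0)$, and more generally for each analytic function $\mu=\mu(\eps)$ from $(0,\infty)$ to $(0,\mu_0)$, it diffuses for all but countably many $\eps>0$;
\item for each fixed $\eps>0$, it diffuses for all but countably many $\mu\in(0,\mu_0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Outside $\bigcup_{\omega\in\mathcal N}\{D_\omega=0\}$ every frequency is passable, so Proposition \ref{shadow} applies. By Lemma \ref{D}, the restriction of $D_\omega$ to any of the curves in (1) and (2) is analytic and not identically zero. It therefore has at most countably many zeros.
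\end{proof}

A non-zero analytic function on $\mathcal P$ can vanish identically on only countably many of the curves $\mu=c\eps^r$ with $r$ fixed. This gives the following consequence.

\begin{corollary}
Let $r>0$. For all but countably many $c>0$, the Hamiltonian \eqref{H} with $\mu=c\eps^r$ diffuses for all but countably many $\eps>0$ such that $c\eps^r<\mu_0$.
\end{corollary}

\begin{remark}
We do not know whether the exceptional sets are empty, and we obtain no bound on the diffusion time. Like Arnold's, our proof uses the fact that all the tori $\{p=q=0,\ I=\omega\}$ survive the perturbation. It does not treat generic analytic perturbations.
\end{remark}

\section{Stable solutions in a complex domain}\label{complex}

\subsection{A fixed point problem}
Let $\Omega$ and $\nu$ be real, and put
$$
d=\frac1{2+|\Omega|},\qquad U=\bigl\{u\in\mathbb C:|\mathrm{Re}\,u|<d,\ |\mathrm{Im}\,u|<\tfrac\pi2-d\bigr\}.
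$$
For $u\in U$ let $\delta=\frac\pi2-|\mathrm{Im}\,u|$ and $\rho(s)=\min\{1,s+\delta\}$. We solve
\begin{equation}\label{scaled}
q''=\kappa\,a(\varphi,t_0+\nu s)\sin q,\qquad\varphi''=\kappa\mu\sin\varphi\,(1-\cos q),\qquad s\ge0,
\end{equation}
in the form
$$
q=q_0(u+s)+\xi(s),\qquad\varphi=\varphi_0+\Omega s+\psi(s),\qquad\xi(0)=\psi(0)=0.
$$
For $\kappa=1$ this is \eqref{EL} in scaled time. The parameter $\kappa$ will be used to vary $\eps$. For $\beta\in\{0.9,\,0.95\}$ we use the norm
$$
\|(\xi,\psi)\|_\beta=\sup_{s\ge0}e^{\beta s}\bigl(|\xi|+\rho|\xi'|+\delta^{-1}\rho^2|\psi'|\bigr).
$$
Since $\int_0^\infty\delta\rho^{-2}e^{-\beta s}ds\le C$, it also controls $\sup|\psi|$. All constants in this section are absolute.

\begin{lemma}\label{fixed}
There are $r_0,\mu_1>0$ such that, for $u\in U$ and complex parameters with $|\mu|,|\kappa-1|<\mu_1$ and $|\mathrm{Im}\,\varphi_0|,|\mathrm{Im}\,t_0|<1$, the problem has a unique solution of norm at most $r_0$. This solution is the same for both values of $\beta$, has norm $O(|\mu|+|\kappa-1|)$, and is holomorphic in $(u,\theta,\mu,\kappa)$.
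\end{lemma}

\begin{proof}
We have $|\cosh(u+s)|^2=\sinh^2(s+\mathrm{Re}\,u)+\sin^2\delta$, which is comparable to $\rho^2e^{2s}$. Write $q_0$ for $q_0(u+s)$ and let $E(s)=1/\cosh(u+s)$. The decaying solution of $\xi''-\xi\cos q_0=f$ with $\xi(0)=0$ is
\begin{equation}\label{green}
\xi(s)=-E(s)\int_0^sE(\sigma)^{-2}\int_\sigma^\infty E(\tau)f(\tau)\,d\tau\,d\sigma .
\end{equation}
If $|f|\le e^{-\beta s}\rho^{-2}$, the inner integral is $O(e^{-(1+\beta)\sigma}\rho^{-2})$ and the outer one is $O(\rho e^{(1-\beta)s})$. Since $E'/E=O(1/\rho)$, we get $|\xi|+\rho|\xi'|\le Ce^{-\beta s}$.

The problem is thus a fixed point equation for a map $\mathcal T$. Its first component is \eqref{green} with
$$
f=(\kappa a-1)\sin q+(\cos\xi-1)\sin q_0+(\sin\xi-\xi)\cos q_0 .
$$
Its second component is the function that vanishes at $0$ and has derivative
\begin{equation}\label{psiprime}
-\kappa\mu\int_s^\infty\sin(\varphi_0+\Omega\sigma+\psi)\,(1-\cos q)\,d\sigma .
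\end{equation}
On the unit ball we have $\cos q_0=O(\rho^{-2})$, $\sin q=O(e^{-\beta s}\rho^{-2})$ and
$$
1-\cos q=O(e^{-2\beta s}\rho^{-2}),\qquad\bigl(e^{\pm i\psi}(1-\cos q)\bigr)'=O(e^{-2\beta s}\rho^{-3}).
$$
Hence $|f|\le C(|\mu|+|\kappa-1|+\|(\xi,\psi)\|_\beta^2)e^{-\beta s}\rho^{-2}$.

We claim that \eqref{psiprime} is $O(|\mu|\delta e^{-2\beta s}\rho^{-2})$. If $\delta\ge1/3$, this follows by taking absolute values. If $\delta<1/3$, then $|\Omega|>1$ and $1/|\Omega|<3d<3\delta$. The claim then follows by integrating the factors $e^{\pm i\Omega\sigma}$ by parts once.

So $\mathcal T$ is holomorphic on the unit ball, and
$$
\|\mathcal T(\xi,\psi)\|_\beta\le C\bigl(|\mu|+|\kappa-1|+\|(\xi,\psi)\|_\beta^2\bigr).
$$
By Cauchy's estimate, $\mathcal T$ is a $\frac12$-contraction of a small ball of radius $r_0$, provided $\mu_1$ is small. Holomorphic dependence follows from the implicit function theorem, since the norms for nearby $u$ are equivalent with constants close to one. The solutions for the two values of $\beta$ agree because $\|\cdot\|_{0.9}\le\|\cdot\|_{0.95}$.
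\end{proof}

We take $\mu_0$ so small that, for $\kappa=1$ and $|\mu|<\mu_0$, the solution has norm less than $r_0/2$.

\subsection{Proof of Theorem \ref{stable}}
Take $u=0$, so that $\rho=1$, and let $\gamma^+$ be the solution with $\kappa=1$. By uniqueness it is real, and $(\xi,\psi)$ is periodic in $\theta$. Item (1) holds with $x^+=\varphi_0-\omega t_0+\psi(\infty)$.

The linear equation $z''=\kappa a(\varphi_0+\Omega s,t_0+\nu s)z$ has a decaying solution $z=e^{-s}+\xi$ with $\xi(0)=0$. It is given by the same contraction, with $E=e^{-s}$ in \eqref{green}. We put $m(\theta)=-\sqrt\eps z'(0)=\sqrt\eps(1+O(\mu))$. The decaying solutions form a one-dimensional space, so $\dot z/z=-m$ along the whole line. This is the formula for $z(t;x)$.

Let $a_\infty(s)=a(\varphi_0+\Omega s+\psi(\infty),t_0+\nu s)$. Then
$$
q''-\kappa a_\infty q=R,\qquad R=\kappa(a\sin q-a_\infty q)=O(e^{-2.7s}).
$$
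Solutions of the homogeneous equation grow at most like $e^{1.1|s|}$. Variation of constants from $+\infty$ therefore gives a particular solution that is $O(e^{-2.7s})$, together with its derivative. It differs from $q$ by a multiple of the decaying solution, and this defines $A$. Let $\zeta$ solve the homogeneous equation with $\zeta(0)=0$ and $\zeta'(0)=1$. Integrating $(q\zeta'-q'\zeta)'=-R\zeta$ gives
\begin{equation}\label{A}
A=\pi+\int_0^\infty R\zeta\,ds .
\end{equation}
Thus $A$ is holomorphic and bounded in the parameters, and $A=4+O(\mu)$ for $\kappa=1$. This proves (2).

To prove (3), fix $\eps_0$. For $\eps$ near $\eps_0$, scale time with $\sqrt{\eps_0}$ instead of $\sqrt\eps$. We obtain \eqref{scaled} with $\kappa=\eps/\eps_0$, $\Omega=\omega/\sqrt{\eps_0}$ and $\nu=1/\sqrt{\eps_0}$. Its solution is small in $\|\cdot\|_{0.95}$. After rescaling time it lies in the uniqueness ball for $\|\cdot\|_{0.9}$, and so it is $\gamma^+$. It is therefore enough to study the dependence on $(\Omega,\theta,\mu,\kappa)$.

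Let $F$ be one of $S^+/\sqrt{\eps_0}$, $\psi(\infty)$, $A$ and $m/\sqrt{\eps_0}$. For $\ell\ge1$, let $F_\ell$ be the same quantity for the problem in which $\mu$ is replaced by zero for $s>\ell$. No integration by parts was used for $u=0$. Hence the proof of Lemma \ref{fixed} applies to the truncated problem for complex $\Omega$ with $|\mathrm{Im}\,\Omega|<1/\ell$, and $F_\ell$ is holomorphic and bounded there.

The problems for $\ell$ and $2\ell$ differ only for $s>\ell$. There the right-hand sides, evaluated at a fixed point, are $O(e^{-0.95s})$. So the two fixed points differ by $O(e^{-0.05\ell})$ in $\|\cdot\|_{0.9}$. Consequently
$$
|F_{2\ell}-F_\ell|\le Ce^{-c\ell}\qquad\text{for }|\mathrm{Im}\,\Omega|<1/(2\ell).
$$
For $A$ we use \eqref{A}. On $[0,\ell]$ the changes of $R$ and $\zeta$ are $O(e^{-0.05\ell}e^{-1.8s})$ and $O(e^{-0.05\ell}se^{1.1s})$, and the rest of the integral is $O(e^{-1.6\ell})$. In the same way $F_\ell\to F$ for real $\Omega$. Cauchy's estimate now gives
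$$
|\partial_\Omega^nF|\le C\,n!\sum_{\ell=1,2,4,\dots}(2\ell)^ne^{-c\ell}\le C^{n+1}(n!)^2,
$$
uniformly for real $\Omega$ and for complex $(\theta,\mu,\kappa)$ as in Lemma \ref{fixed}. This proves admissibility and the bound on $\partial_\omega^2S^+$.

The first two identities in \eqref{dS} are the first variation formula. For the third, note that the action is stationary in $(\xi,\psi)$ at the solution. In the truncated problem the derivative of the scaled action with respect to $\Omega$ is therefore $\int_0^\infty s\psi''\,ds=-\psi(\infty)$. It remains to let $\ell\to\infty$.
\qed

\subsection{Proof of Theorem \ref{split}}
Let $\kappa=1$. The symmetry $(q,\varphi,t)\mapsto(-2\pi-q,-\varphi,-t)$ takes the stable solution with data $(-u,-\theta)$ to an unstable solution that ends at $(q_0(u),\theta)$. At this point the difference between the values of $\varphi'$ on the unstable and the stable solution is
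$$
\Theta(u,\theta)=\psi'(0;-u,-\theta)-\psi'(0;u,\theta).
$$
This function is holomorphic for $u\in U$ and $|\mu|<\mu_1$, and it is $O(1/\delta)$. Its first order term in $\mu$ is given by \eqref{psiprime} with $\xi=\psi=0$. By \eqref{residue} and Cauchy's estimate,
$$
\Theta(u,\theta)=\mu K(\Omega)\sin(\varphi_0-\Omega u)+O(\mu^2/\delta).
$$
Take $\varphi_0=\pi/2$ and $u=i(\pi/2-2d)$. Since $|\Omega|d<1$, the coefficient of $\mu$ is
$$
K(\Omega)\cosh\bigl(\Omega(\tfrac\pi2-2d)\bigr)\ge c/d,
$$
while the remainder is $O(\mu^2/d)$. So $\Theta\ne0$ at this point for $0<\mu<\mu_0$, with $\mu_0$ independent of $\Omega$ and $\nu$.

Suppose now that $\Delta$ is constant. By \eqref{dS}, the solutions $\gamma^-$ and $\gamma^+$ have the same $\dot\varphi$ and the same energy at each real $\theta$. Both have $\dot q>0$ there, so they form a single orbit.

Let $u<0$ be close to zero. The unstable solution through $(q_0(u),\theta)$ reaches $q=-\pi$ shortly afterwards, at some $\theta'$. By the uniqueness in Lemma \ref{fixed}, it is the unstable solution through $(-\pi,\theta')$, and so it continues as $\gamma^+(\theta',\omega)$. By uniqueness again, it is also the stable solution through $(q_0(u),\theta)$. Hence $\Theta(u,\theta)=0$ for these $u$, and therefore on all of $U$. This is a contradiction.
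\qed

\subsection{Proof of Lemma \ref{D}}
Analyticity is part of Theorem \ref{stable}. Stationarity of the action, \eqref{residue} and Cauchy's estimate in $\mu$ give
$$
\Delta/\sqrt\eps=8-\mu\bigl(K(\Omega)\cos\varphi_0+K(\nu)\cos t_0\bigr)+O(\mu^2),
$$
uniformly in a fixed complex strip in $\theta$. Hence
$D_\omega=\eps\mu^2\bigl(K(\Omega)K(\nu)+O(\mu)\bigr)$
with an absolute constant. If $\eps\ge\max\{1,\omega^2\}$, then $K(\Omega)K(\nu)\ge K(1)^2$. Both assertions follow.
\qed

\section{Transitions}\label{transitions}

\subsection{Proof of Proposition \ref{trans}}
We work in the scaled time $s=\sqrt\eps(t-t_1)\in[0,T]$. By \eqref{Phi}, the solutions $\gamma^+(\theta_1,\tilde\omega)$ and $\gamma^-(\theta_2,\tilde\omega)$ are asymptotic to the same line $\varphi=x+\tilde\omega t$. Write them as $(q_i,\,x+\tilde\omega t+\psi_i)$, $i=1,2$.

Let $\chi_1$ be a smooth cut-off of fixed shape, equal to $1$ for $s\le2T/3$ and to $0$ for $s\ge2T/3+1$. Let $\chi_2(s)=\chi_1(T-s)$, and define
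$$
\bar\gamma=(\bar q,\bar\varphi)=(\chi_1q_1+\chi_2q_2,\ x+\tilde\omega t+\chi_1\psi_1+\chi_2\psi_2).
$$
This path solves the equations outside $Z=[T/3-1,\,2T/3+1]$. On $Z$ we have $q_i=O(e^{-0.3T})$ and $\psi_i=O(e^{-0.6T})$, with two derivatives. Let $a_\infty=a(x+\tilde\omega t,t)$ and $\mathcal L=-\partial_s^2+a_\infty$. Then $\mathcal Lq_i=O(e^{-0.9T})$ on $Z$, and $[\mathcal L,\chi_i]q_i=O(e^{-0.6T})$. So $\bar\gamma$ satisfies the equations with an error $O(e^{-0.6T})$.

We next show that the second variation at $\bar\gamma$ is positive. If $\xi(0)=0$ and $\ell>0$, then
$$
\int_0^\ell\Bigl(\xi'^2-\frac{2\xi^2}{\cosh^2s}\Bigr)ds=\int_0^\ell\Bigl(\xi'-\frac{2\xi}{\sinh2s}\Bigr)^2ds+\frac{2\xi(\ell)^2}{\sinh2\ell}\ge0 .
$$
So $\int_0^\ell(\xi'^2+\xi^2\cos q_0)$ is at least $\int_0^\ell\xi^2$. It is also at least $\int_0^\ell(\xi'^2-\xi^2)$, and hence at least $\frac13\int_0^\ell(\xi'^2+\xi^2)$.

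We use this on each half of $[0,T]$, with $s$ measured from the nearer end. For a variation $(\xi,\eta)\in H^1_0$, the remaining terms of the second variation are $\int\eta'^2$ and terms bounded by
$$
(C\mu+o(1))\int\bigl(\xi^2+e^{-1.8s}\eta^2\bigr)ds .
$$
Since $\eta(s)^2\le s\int\eta'^2$, the second variation is at least $\frac14\int(\xi'^2+\xi^2+\eta'^2)$ for $\mu<\mu_0$ and large $T$. This is at least $cT^{-2}\|(\xi,\eta)\|_{H^1}^2$.

The second variation is Lipschitz on $H^1$, uniformly in $T$. Thus the action is strictly convex on a ball of radius $c'T^{-2}$ about $\bar\gamma$. It has a unique critical point there, at distance $O(T^3e^{-0.6T})$ from $\bar\gamma$, and the two actions differ by $O(T^3e^{-1.2T})$. The equations then give the estimates on the velocities. Smoothness and equivariance follow from non-degeneracy and local uniqueness.

It remains to compute the action of $\bar\gamma$ for $L_{\tilde\omega}$. Replace the scaled Lagrangian by $\frac12(q'^2+a_\infty q^2)$ along $\bar\gamma$ on $Z$, along $\gamma^+$ for $s\ge T/3-1$, and along $\gamma^-$ for $s\le2T/3+1$. The total error is $O(Te^{-1.2T})$. Now subtract the actions of $\gamma^\pm$ from that of $\bar\gamma$, and integrate by parts. The boundary terms cancel, and what is left is
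\begin{multline*}
\frac12\int_Z\bar q\,\mathcal L\bar q\,ds+O(Te^{-1.2T})
=\frac12\int\bigl(q_2[\mathcal L,\chi_1]q_1+q_1[\mathcal L,\chi_2]q_2\bigr)ds+O(Te^{-1.2T})\\
=\frac12\int(\chi_2'-\chi_1')(q_1'q_2-q_1q_2')\,ds+O(Te^{-1.2T}).
\end{multline*}
By Theorem \ref{stable}(2), on $Z$ we have
$$
q_1=-(1+o(1))e^{y^+(\theta_1)}z(t;x),\qquad q_2=(1+o(1))e^{y^-(\theta_2)}z(-t;-x),
$$
and the same holds for the derivatives. The Wronskian of $z(t;x)$ and $z(-t;-x)$ is the constant $\varpi(x)$. Both $\dot q_1q_2$ and $-q_1\dot q_2$ are positive, so
$$
\dot q_1q_2-q_1\dot q_2=(1+o(1))\,W(\theta_1,\theta_2,\tilde\omega)\quad\text{on }Z.
$$
The bounds on $m$ and $A$ give the bounds on $W$. In particular all the errors above are $o(W)$. Since $\frac12\int(\chi_2'-\chi_1')\,ds=1$ and $L_0=L_{\tilde\omega}+\tilde\omega\dot\varphi-\tilde\omega^2/2$, we obtain \eqref{action}.
\qed

\subsection{Proof of Proposition \ref{shadow}}
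Consider a sum $\sum S(\theta_i,\theta_{i+1})$. By the first variation formula, its gradient with respect to an intermediate point is
\begin{equation}\label{jump}
(\dot\varphi_{\rm in}-\dot\varphi_{\rm out},\ H_{\rm out}-H_{\rm in}),
\end{equation}
computed on the incoming and outgoing solutions. Both solutions have $\dot q>0$ at that point. If \eqref{jump} vanishes, they therefore form one orbit, with $q$ taken modulo $2\pi$. The gradients of $\Delta$ and $\Delta_2$ are given by the same formula, with $\gamma^-$ as the first and $\gamma^+$ as the last solution.

For each $\omega$ fix a block $B_\omega$. Its elements are points or pairs of points of $\R^2$, which we call clusters. Suppose that a cluster in a $2\pi\Z^2$-translate of $B_\omega$ is preceded and followed by very long transitions, with slopes close to $\omega$. By Proposition \ref{trans}, the gradient of the sum with respect to the cluster is then uniformly close to $\nabla\Delta$ or $\nabla\Delta_2$. So there is $r(\omega)>0$ with the following property: if both transitions have $T>1/r(\omega)$ and slopes within $r(\omega)$ of $\omega$, this gradient satisfies the boundary conditions of the block.

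By compactness of segments of $\R$, we can choose numbers $\bar\omega_0,\bar\omega_1,\dots$ and $\omega_1,\omega_2,\dots$ such that $\bar\omega_{i-1}$ and $\bar\omega_i$ are within $r(\omega_i)/2$ of $\omega_i$, and $\bar\omega_{i_l}\in U_l$ for some $i_1<i_2<\cdots$.

Let $B_0$ be a single point. Choose translates $B_i$ of $B_{\omega_i}$ one after another, so that all transitions from $B_i$ to $B_{i+1}$ are very long and have slopes very close to $\bar\omega_i$. We can do this so that the property above applies to every $B_i$, $i\geq1$, and so that $\dot\varphi\in U_l$ at the middle of every transition from $B_{i_l}$ to $B_{i_l+1}$.

Fix $N$ and a cluster in $B_{N+1}$. The sum of the actions is a smooth function near $\Pi=B_1\times\dots\times B_N$. We apply Wa\.zewski's argument to its negative gradient flow. Let $\mathbb B\subset\Pi$ be the product of the following sets: an interior point of each block of type (a), the whole of each block of type (b), and the segment joining the midpoints of the outward sides of each block of type (c). Then $\mathbb B$ is a topological ball, and there is a natural projection $\Pi\to\mathbb B$.

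A trajectory leaves $\Pi$ exactly when one of its components reaches an outward face, and it crosses that face transversally. Suppose that all trajectories starting in $\mathbb B$ left $\Pi$. The exit map would be continuous, and its composition with the projection would retract $\mathbb B$ onto its boundary. This is impossible. So some trajectory stays in $\Pi$, and it accumulates at a critical point.

Letting $N\to\infty$ along a diagonal subsequence, we obtain clusters in all the $B_i$ at which every jump \eqref{jump} vanishes. They define the required orbit.
\qed

\section{A Hill equation}\label{hill}

Let $\omega=h/k\ne0$ be in lowest terms, with $k>0$. The equation $\ddot z=\eps a(x+\omega t,t)z$ has period $2\pi k$. By Theorem \ref{stable}(2), its Floquet multipliers are $e^{\pm\Lambda(x)}$, where
$$
\Lambda(x)=b_{(h,k)}(x)\ge1.8\pi k\sqrt\eps .
$$

\begin{lemma}\label{floquet}
The function $\Lambda$ has period $2\pi/k$. If $(\omega,\eps,\mu)$ stays in a compact subset of $\R\times\mathcal P$, then $|\Lambda(0)-\Lambda(\pi/k)|\ge e^{-Ck}$ for all large $k$.
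\end{lemma}

\begin{proof}
On $L^2(\R/2\pi k\Z)$ let $G=\eps(\eps-\partial_t^2)^{-1}$. Let $V_x$ be multiplication by $\mu(\cos(x+\omega t)+\cos t)$. Hill's formula \cite[Chapter II]{MW} states that
$$
\det(1-GV_x)=\frac{\cosh\Lambda(x)-1}{\cosh(2\pi k\sqrt\eps)-1}.
$$
The operator $G$ is of trace class and $\|GV_x\|\le2\mu<1$. Hence
$$
F(x):=-\log\det(1-GV_x)=\sum_{N\ge1}\frac1N\operatorname{tr}(GV_x)^N .
$$

In the basis $e^{int/k}$, $n\in\Z$, the operator $G$ is diagonal, with positive entries $\eps/(\eps+n^2/k^2)$. The operator $V_x$ shifts $n$ by $\pm h$ with weight $\frac\mu2e^{\pm ix}$, and by $\pm k$ with weight $\frac\mu2$. Each trace is a sum over closed paths in $\Z$. In a closed path, the signed number of steps $\pm h$ is a multiple of $k$. Therefore
$$
F(x)=\sum_{j\in\Z}c_je^{ijkx},\qquad c_j\ge0,\qquad\sum c_j=F(0)<\infty .
$$
This proves the periodicity, and it gives $F(0)-F(\pi/k)\ge2c_1$.

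Consider $k$ steps equal to $h$ and $|h|$ steps equal to $-k\operatorname{sign}h$. Starting from $0$, take a positive step when the current position is non-positive, and a negative step otherwise. We obtain a closed path of length $N=k+|h|$ that stays in $|n|\le k+|h|$. Its contribution gives
$$
c_1\ge\frac1N\Bigl(\frac\mu2\cdot\frac{\eps}{\eps+(1+|\omega|)^2}\Bigr)^N\ge e^{-Ck}.
$$
Finally, the derivative of $\log(\cosh\Lambda-1)$ is $\coth(\Lambda/2)$, which is at most $2$ for large $k$.
\end{proof}

\section{Proof of Theorem \ref{count}}\label{proofcount}

The proof has four steps. In the first two we fix $(\eps,\mu)$ and an irrational $\omega$ that is not passable, and we derive a cohomological equation. Constants there may depend on these data. In the third step we continue the terms of the equation to nearby parameters. In the last step we evaluate them at resonances.

\medskip
\textbf{Step 1.} \emph{The set of minima of $\Delta$.}
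Let $\Delta_*=\min\Delta$ and $\mathcal M=\{\Delta=\Delta_*\}\subset\R^2$. By Theorem \ref{split}, $\Delta$ attains a regular value, which is larger than $\Delta_*$. Take a component of this level set in the torus $\R^2/2\pi\Z^2$. It is a simple closed curve. It is not contractible, since otherwise a lift of it would bound a block of type (a) or (b).

Let $\bv\in\Z^2$ be its homology class, and complete $\bv$ to a basis $\bv,\bw$ of $\Z^2$. The lifts of the curve cut the plane into closed strips $\Sigma_j=\Sigma_0+2\pi j\bw$, $j\in\Z$. Each strip is invariant under translation by $2\pi\bv$, with compact quotient. The set $\mathcal M_j=\mathcal M\cap\Sigma_j$ is non-empty and lies in the interior of $\Sigma_j$.

Since $\omega$ is irrational, $\sh\bv\ne0$. So $x^+$ and $x^-$ are proper on each strip. The vector $\bw-\frac{\sh\bw}{\sh\bv}\bv$ is a non-zero multiple of $(\omega,1)$. We choose the sign of $\bw$ so that the multiple is positive.

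We shall use the following observation twice.

\begin{quotation}
\textit{Let $f$ be a smooth function on a closed region. Suppose that both are invariant under a translation, with compact quotient, and that $f$ attains its minimum only at interior points. Let $x$ be a continuous function that changes by $\sh\bv$ under the translation. If $f$ has no block, then $x$ takes every real value on the set of minimum points.}
\end{quotation}

Indeed, if a value $x_0$ is omitted, then so is $x_0+\sh\bv$. The part of the region where $x$ lies between these two values is compact and contains a minimum point, and $f>\min f$ on its boundary. In this part, the sublevel set of a regular value slightly above $\min f$ is a block of type (a).

Applied to $\Delta$ on $\Sigma_j$, the observation gives $x^\pm(\mathcal M_j)=\R$. We can therefore define
$$
Y_j^\pm(x)=\min\{y^\pm(\theta):\theta\in\mathcal M_j,\ x^\pm(\theta)=x\}.
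$$
By analytic selection, outside a locally finite set of values of $x$ the minimum is attained at a point that depends analytically on $x$. By \eqref{shift}, for $\bn\in j\bw+\Z\bv$,
\begin{equation}\label{Yshift}
Y_{i+j}^+(x+\sh\bn)=Y_i^+(x)+b_\bn(x),\qquad Y_j^-(x+\sh\bn)=Y_0^-(x)+b_{-\bn}(-x).
\end{equation}

\medskip
\textbf{Step 2.} \emph{Orbits with two excursions.} We prove the following.

\begin{quotation}
\textit{For every $j\in\Z$, the function $Y_j^+-Y_0^+$ is equal to a constant outside a locally finite set.}
\end{quotation}

For $i\in\{0,1\}$ and large $j$, consider $\Delta_2$ on
$$
\mathcal R_{ij}=\{(\theta_1,\theta_2)\in\Sigma_i\times\Sigma_j:|x^+(\theta_1)-x^-(\theta_2)|\le1\}.
$$
The function and the region are invariant under simultaneous translation by $2\pi\bv$, and the quotient is compact. On $\mathcal R_{ij}$ we have
$$
\theta_2-\theta_1=2\pi j\Bigl(\bw-\frac{\sh\bw}{\sh\bv}\bv\Bigr)+O(1),
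$$
so $T$ is comparable to $j$. By \eqref{Phi},
\begin{equation}\label{penalty}
\begin{gathered}
\Phi(\tilde\omega)-\Phi(\omega)\ge\frac cj\,|x^+(\theta_1)-x^-(\theta_2)|^2,\\
|\tilde\omega-\omega|\le\frac Cj\,|x^+(\theta_1)-x^-(\theta_2)| .
\end{gathered}
\end{equation}
Let $e_{ij}$ be the minimum of $\Delta_2-2\Delta_*$ on $\mathcal R_{ij}$. By \eqref{Delta2} it is positive, and $\Delta_2-2\Delta_*\ge c/j$ on the boundary of $\mathcal R_{ij}$.

Fix $x\in\R$. At a pair of points that realize $Y_i^+(x)$ and $Y_j^-(x)$ we have $\tilde\omega=\omega$. Hence \eqref{Delta2} gives $e_{ij}\le Ce^{-cj}$ and, as $j\to\infty$,
\begin{equation}\label{upper}
\log e_{ij}\le Y_i^+(x)+Y_j^-(x)+\log\varpi(x)+o(1).
\end{equation}
In particular the minimum is attained only at interior points. By the observation of Step 1, there is a minimum point $(\theta_1,\theta_2)$ with $x^+(\theta_1)=x$.

At this point the quantities $\Delta(\theta_1)-\Delta_*$, $\Delta(\theta_2)-\Delta_*$ and $\Phi(\tilde\omega)-\Phi(\omega)$ are non-negative, and their sum is at most $e_{ij}$. We apply \eqref{penalty} and the \L ojasiewicz inequality. With a smaller $c>0$, they give points $\theta_1^*\in\mathcal M_i$ and $\theta_2^*\in\mathcal M_j$ such that
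$$
\theta_1-\theta_1^*,\quad\theta_2-\theta_2^*,\quad\tilde\omega-\omega,\quad x_1-x,\quad x_2-x
$$
are all $O(e^{-cj})$. Here $x_1=x^+(\theta_1^*)$ and $x_2=x^-(\theta_2^*)$.

The point $\theta_1$ stays bounded and $\theta_2=O(j)$. By the definition of $y^\pm$, the first derivatives of $\log W$ with respect to $(\theta_1,\theta_2,\omega)$ are therefore $O(j^2)$. It follows that
\begin{equation}\label{lower}
\begin{split}
\log e_{ij}&\ge\log W(\theta_1,\theta_2,\tilde\omega)-o(1)=\log W(\theta_1^*,\theta_2^*,\omega)-o(1)\\
&\ge Y_i^+(x_1)+Y_j^-(x_2)+\log\varpi(x)-o(1).
\end{split}
\end{equation}

Now let $j\to\infty$ along a sequence for which there are $\bn\in j\bw+\Z\bv$ with $\sh\bn\to0$. Such a sequence exists and does not depend on $x$. Suppose that $Y_0^+$, $Y_1^+$ and $Y_0^-$ are continuous at $x$. Since $b_{-\bn}'=O(j)$, \eqref{Yshift} gives
$$
Y_j^-(x_2)-Y_j^-(x)=Y_0^-(x_2-\sh\bn)-Y_0^-(x-\sh\bn)+O(je^{-cj})\longrightarrow0 .
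$$
So \eqref{lower} shows that \eqref{upper} is an equality along this sequence. Subtracting the cases $i=1$ and $i=0$, we find
$$
Y_1^+(x)-Y_0^+(x)=\lim\log\frac{e_{1j}}{e_{0j}} .
$$
The right-hand side does not depend on $x$. This proves the assertion for $j=1$. By \eqref{Yshift}, each difference $Y_{j+1}^+-Y_j^+$ is a translate of $Y_1^+-Y_0^+$, and the general case follows.

Choose an open interval $J$ and an analytic arc $\Gamma:J\to\mathcal M_0$ with $x^+(\Gamma(x))=x$ and $y^+(\Gamma(x))=Y_0^+(x)$. Put $Y=y^+\circ\Gamma$. The assertion just proved and \eqref{Yshift} give the cohomological equation
\begin{equation}\label{cohom}
Y'(x+\sh\bn)-Y'(x)=b_\bn'(x)\qquad\text{whenever }\bn\in\Z^2\text{ and }x,\,x+\sh\bn\in J .
\end{equation}
It holds first outside a locally finite set of $x$, and then everywhere by continuity.

\medskip
\textbf{Step 3.} \emph{Continuation in the parameters.}
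The function $\Delta$ is analytic and not constant, and its gradient vanishes on $\Gamma$. Consider the lowest positive order at which some derivative of $\Delta$ is not identically zero on $\Gamma$. We find a derivative $\partial_\theta^\alpha\Delta$, of order one less, that vanishes on $\Gamma$ and has non-zero gradient at some point of $\Gamma$. The map $(\partial_\theta^\alpha\Delta,x^+)$ is a local diffeomorphism at that point, because $x^+(\Gamma(x))=x$.

Define a \emph{chart} to be the following data:
\begin{itemize}
\item a multi-index $\alpha$;
\item a closed disc $V\subset\R^2$ with rational centre and radius;
\item rational numbers $x_0$ and $\delta\in(0,1)$;
\item two vectors $\bn^\pm\in\Z^2$ with positive second components.
\end{itemize}
There are countably many charts. The domain $\mathcal O$ of a chart is the set of $(\omega,\eps,\mu)\in\R\times\mathcal P$ such that:
\begin{itemize}
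\item $(\partial_\theta^\alpha\Delta,x^+)$ is an embedding of $V$;
\item the image of the interior of $V$ contains $\{0\}\times[x_0-3\delta,x_0+3\delta]$;
\item $-\delta<\sh{\bn^-}<0<\sh{\bn^+}<\delta$.
\end{itemize}
This set is open. On $\mathcal O$ let $\Gamma(x)\in V$ be the preimage of $(0,x)$, let $Y=y^+\circ\Gamma$, and define
$$
G_\pm(x;\omega,\eps,\mu)=Y'(x+\sh{\bn^\pm})-Y'(x)-b_{\bn^\pm}'(x),\qquad|x-x_0|\le2\delta .
$$
By Theorem \ref{stable}(3) and the implicit function theorem, the functions $G_\pm$ are admissible. They are defined whether or not $\omega$ is passable, and also when $\omega$ is rational.

For irrational $\omega$, the numbers $\sh\bn$ with $n_2>0$ are dense in $\R$. Thus \eqref{cohom} proves the following.

\begin{quotation}
\textit{If $\omega$ is irrational and not passable for $(\eps,\mu)$, then $(\omega,\eps,\mu)$ lies in the domain of a chart for which $G_\pm(\,\cdot\,;\omega,\eps,\mu)\equiv0$.}
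\end{quotation}

\medskip
\textbf{Step 4.} \emph{Resonances.}
Suppose that the theorem is false. Then for some chart the common zero set of the functions $G_\pm(x;\cdot)$, with $x$ rational, has uncountable projection to the $\omega$-axis. Let $\omega_*$ and $(\eps,\mu)=g(\omega)$ be given by Lemma \ref{zeros}. By \eqref{flat} and continuity in $x$,
$$
|G_\pm(x;\omega,g(\omega))|\le Ce^{-c/|\omega-\omega_*|}\qquad\text{for }|x-x_0|\le2\delta
$$
and $\omega$ near $\omega_*$.

Since $\omega_*$ is irrational, there are reduced fractions $h/k$ with $k$ arbitrarily large and $|h/k-\omega_*|<k^{-2}$. From now on let $\omega=h/k$ and $(\eps,\mu)=g(h/k)$. For large $k$ this point lies in $\mathcal O$, and
\begin{equation}\label{tiny}
|G_\pm|\le Ce^{-ck^2}.
\end{equation}

Write $\sh{\bn^\pm}=\pm2\pi k_\pm/k$. The $k_\pm$ are positive integers, and $k_++k_-\le k$ because $\delta<1$. Form a list $\bn_1,\dots,\bn_N$ consisting of $k_-$ copies of $\bn^+$ and $k_+$ copies of $\bn^-$. Its sum $\bn$ satisfies $\sh\bn=0$ and has positive second component. So $\bn=l(h,k)$ for some integer $l\ge1$.

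As in Section \ref{hill}, we can order the list so that all partial sums of the numbers $\sh{\bn_i}$ lie in $[-\delta,\delta]$. For $|x-x_0|\le\delta$, evaluate the function $G_\pm$ corresponding to $\bn_i$ at the point $x+\sh{\bn_1+\dots+\bn_{i-1}}$, and sum over $i$. The terms containing $Y'$ cancel. By \eqref{cocycle}, the remaining terms add up to $-b_\bn'(x)=-l\Lambda'(x)$. Hence \eqref{tiny} gives
$$
|\Lambda'(x)|\le Cke^{-ck^2}\qquad\text{for }|x-x_0|\le\delta .
$$
For large $k$ this interval contains a full period of $\Lambda$, so the bound holds for all $x$. But $(h/k,g(h/k))$ converges to a point of $\R\times\mathcal P$, and Lemma \ref{floquet} gives $|\Lambda(0)-\Lambda(\pi/k)|\ge e^{-Ck}$. The two estimates are incompatible for large $k$, and the theorem follows.
\qed

\end{document}
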